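\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\rr}{{\mathfrak r}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\bn}{\bar\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Pinching estimates and round points]
{Pinching estimates and round points for curvature flows of degree one and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10; Secondary 35K55, 35B50}

\begin{abstract}
Convex hypersurfaces moving by a power $f^\alpha$ of a degree one function of
the principal curvatures are shown to contract to round points, without initial
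pinching, in two new situations. For $\alpha=1$ and speeds regular at the
boundary of the positive cone, either one of the two concavity conditions in a
theorem of Andrews is needed only on that boundary. The resulting condition is
necessary as well as sufficient, which settles a case left open by Andrews,
McCoy and Zheng. For $\alpha>1$ convergence holds, in an explicit range of
$\alpha$, for every inverse-concave $f$ with $f(0,\dots,0,1)>0$. Examples
include $H^\alpha$ with $1<\alpha\le 1+\frac2{n-1}$ in every dimension $n\ge3$,
$\sum\kappa_i^2$ for $n\le7$, and $\sum\kappa_i^\alpha$ for all $\alpha>1$ when
$n\le4$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the flow
\begin{equation}\label{eq:flow}
\frac{\partial x}{\partial t}=-f(\kappa_1,\dots,\kappa_n)^\alpha\,\nu,
\qquad \alpha\ge1,
\end{equation}
of closed strictly convex hypersurfaces $M_t=x_t(M)$ in $\R^{n+1}$, $n\ge2$.
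Here $\nu$ is the outward normal, $0<\kappa_1\le\dots\le\kappa_n$ are the
principal curvatures, and $f$ is homogeneous of degree one. Our purpose is to
extend the pinching estimate of Andrews \cite{A3}, and the convergence theorem
which follows from it, by weakening the concavity hypotheses on $f$ and by
allowing $\alpha>1$.

\subsection{Pinching estimates}

Let $h$ be the second fundamental form and $H$ its trace. Write $F=f(\kappa)$,
$S=F^\alpha$ and $\cL=\dot S^{kl}\nabla_k\nabla_l$, where dots denote
derivatives with respect to $h$. The Weingarten map satisfies
\begin{equation}\label{eq:h}
(\partial_t-\cL)h^i_j=\ddot S(\nabla^ih,\nabla_jh)+\dot S(h^2)h^i_j
-(\alpha-1)S\,(h^2)^i_j .
\end{equation}
The difficulty in controlling $\kappa_n/\kappa_1$ lies in the first term on the
right. For $\alpha=1$, Andrews showed that the inequality
$\kappa_1\ge\varepsilon H$ is preserved if $f$ is both concave and
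inverse-concave. We use two other lower barriers for $\kappa_1$.

For $\alpha=1$ the barrier has the form $\varepsilon Fe^{\Lambda u}$, where $u$
is a bounded, scale-invariant, strict subsolution. If $f$ is inverse-concave
only on the boundary of the positive cone, the unfavourable gradient terms are
of order $\varepsilon$, and the strictness of $u$ absorbs them when $\Lambda$ is
large. A version of this argument also applies to the principal radii.

For $\alpha>1$ the barrier is not homogeneous. We show that the maximum of
\[
F^\alpha\Big(\frac1{\kappa_1}-\frac1F\Big)
\]
does not increase, so that the pinching improves wherever the curvature is
large. Precise statements are in Section \ref{sec:estimates}.

\subsection{Evolving hypersurfaces}

By a \emph{speed} we mean a smooth symmetric function $f$ on the positive cone
$\Gamma_+\subset\R^n$ which is homogeneous of degree one, has positive first
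derivatives, and is normalised by $f(1,\dots,1)=1$. Its \emph{dual} is the speed
$f_*(x)=f(x_1^{-1},\dots,x_n^{-1})^{-1}$, and $f$ is \emph{inverse-concave} if
$f_*$ is concave. Every speed extends continuously to $\bar\Gamma_+$
\cite[Lemma 1]{AMZ}, and we put
\[
\delta=f(0,\dots,0,1).
\]
A speed is \emph{regular at the boundary} if it extends smoothly, with positive
first derivatives, near each point of $\partial\Gamma_+$ at which it is
positive. It is \emph{inverse-concave on the boundary} if the function
$f(0,\cdot)$ of $n-1$ positive variables is either identically zero or
inverse-concave. The power means are denoted by
$H_r=(\frac1n\sum_ix_i^r)^{1/r}$.

The flow \eqref{eq:flow} has the \emph{round point property} if the following
holds for every smooth strictly convex embedding $x_0$ of a closed connected
manifold $M$. The maximal smooth strictly convex solution, defined on $[0,T)$,
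converges to a point $z$ as $t\to T$, and the embeddings
\[
\frac{x_t-z}{\ell(t)},\qquad \ell(t)=\big((1+\alpha)(T-t)\big)^{\frac1{1+\alpha}},
\]
converge in $C^\infty$ to an embedding whose image is the unit sphere.

For $\alpha=1$ this property was proved by Huisken \cite{Hu} for the mean
curvature and by Chow \cite{Ch} for the $n$th root of the Gauss curvature.
Andrews \cite{A1,A3,A4} proved it when $n=2$, when $f$ is convex, when $f$ is
concave and vanishes on $\partial\Gamma_+$, and when $f$ is concave and
inverse-concave. Andrews, McCoy and Zheng \cite{AMZ} obtained a pinching
estimate when $f_*$ is concave and vanishes on $\partial\Gamma_+$. They also
found that inverse-concavity of $f$ on the boundary governs the preservation of
convexity, and that of $f_*$ the preservation of smoothness. They observed that
a strict form of the boundary condition gives pinching, and raised the
possibility that under the weak form the ratio of circumradius to inradius
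could become unbounded.

For $\alpha>1$, Andrews and McCoy \cite{AM} proved convergence for all speeds
when the initial hypersurface is sufficiently pinched, following Chow \cite{Ch}
and Schulze \cite{Sz}. Without pinching there are results for surfaces
\cite{A2,Sn,Sz,AC}, for axially symmetric hypersurfaces \cite{LWW}, and for
self-similar solutions \cite{GLW}. In higher dimensions the round point property
is known for powers of the Gauss curvature \cite{AGN,BCD}, and, by recent work
of Luo, Wei, Zhang and Zhou \cite{LWZZ}, for the elementary symmetric functions
$\sigma_k$ themselves. Both results rest on integral quantities special to those
speeds. To our knowledge it was not known for any power $\alpha>1$ of the mean
curvature in any dimension $n\ge3$.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $f$ be a speed and $n\ge2$. The flow \eqref{eq:flow} has the round point
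property in each of the following cases:
\begin{enumerate}
\item $\alpha=1$, and $f$ is concave, regular at the boundary, and
inverse-concave on the boundary;
\item $\alpha=1$, and $f_*$ is concave, regular at the boundary, and
inverse-concave on the boundary;
\item $\alpha>1$, $f$ is inverse-concave, and
$(\alpha-1)(2\alpha+1)\le2\alpha^2\delta$;
\item $\alpha>1$, $f$ is convex, $(\alpha-1)(2\alpha-1)\le2\alpha^2\delta$, and
either $\alpha\le2n$ or $f=H_\alpha$;
\item $f=H/n$, $n\ge3$, and $1<\alpha\le1+\frac2{n-1}$.
\end{enumerate}
\end{theorem}

Cases (1) and (2) contain the cases of Andrews' theorem in which $f$ is convex,
or concave and zero on the boundary. They contain the concave and
inverse-concave case whenever $f$ or $f_*$ is regular at the boundary.

These two cases are sharp. Suppose that $\alpha=1$ and that $f$ (respectively
$f_*$) is concave and regular at the boundary, but not inverse-concave on the
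boundary. By \cite[Sections 4 and 5]{AMZ}, some smooth strictly convex
hypersurface then loses convexity (respectively smoothness) while its inradius
is still positive. Hence we have a characterisation.

\begin{corollary}\label{cor:iff}
Let $\alpha=1$, and suppose that one of $f$ and $f_*$ is concave and regular at
the boundary. Then \eqref{eq:flow} has the round point property if and only if
that function is inverse-concave on the boundary.
\end{corollary}

The remaining cases give, among others, the following flows.

\begin{corollary}\label{cor:examples}
The round point property holds for
\begin{enumerate}
\item[(a)] $f^\alpha$ with $f$ inverse-concave and $1<\alpha\le1+2\delta/3$;
\item[(b)] $f^\alpha$ with $f$ convex and $1<\alpha\le1+2/n$;
\item[(c)] $H_2^2=\frac1n\sum\kappa_i^2$ for $n\le7$, and $(H/n)^2$ for $n=3$;
\item[(d)] $H_\alpha^\alpha=\frac1n\sum\kappa_i^\alpha$ for all $\alpha>1$, if
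$n\le4$.
\end{enumerate}
\end{corollary}

No novelty is claimed for the explicit examples when $n=2$; see
\cite{Sn,Sz,AC}. The ranges of $\alpha$ are unlikely to be optimal. Large powers
of $H$ remain open, and for $\alpha>1$ our method does not reach speeds with
$\delta=0$.

Several ideas are borrowed. The product of the speed with a difference of
principal radii was used for surfaces in \cite{A2,Sn,Sz,AC}. Products of the
speed with a radius of curvature appear in \cite{BCD,GLW,LWZZ}. Lynch \cite{Ly}
combined $\kappa_1$ with a strict subsolution to prove convexity estimates.
Treating all small eigenvalues together, with a concave correction, is a device
from constant rank theorems \cite{BG}.

\section{Classes of speed functions}

For a symmetric function $f$ let $F(A)$ be its value at the eigenvalues of the
symmetric matrix $A$; this is as smooth as we need, since it is $C^\infty$
wherever $f$ is. At $A=\diag(a_1,\dots,a_n)$ we have
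$\dot F=\diag(\dot f^1,\dots,\dot f^n)$ and, by \cite[Theorem 5.1]{A3},
\begin{equation}\label{eq:hess}
\ddot F(B,B)=\sum_{k,l}\ddot f^{kl}B_{kk}B_{ll}+2\sum_{k<l}f^{[kl]}B_{kl}^2,
\qquad f^{[kl]}=\frac{\dot f^k-\dot f^l}{a_k-a_l}.
\end{equation}
The divided differences $f^{[kl]}$ are components of $\ddot F$, so they extend
smoothly to repeated eigenvalues. A speed $f$ is concave (convex) if and only if
$F$ is, and then $f^{[kl]}\le0$ ($\ge0$).

\begin{lemma}\label{lem:algebra}
Let $f$ be a speed and $A=\diag(a_1,\dots,a_n)$ with $a_1\le\dots\le a_n$.
\begin{enumerate}
\item[(i)] $f$ is inverse-concave if and only if, for all $A>0$ and all
symmetric $B$,
\begin{equation}\label{eq:ic}
\ddot F(B,B)+2\sum_{k,l}\frac{\dot f^k}{a_l}B_{kl}^2\ge\frac2F\,\dot F(B)^2 .
\end{equation}
In that case $\dot F(A^2)\ge F^2$.
\item[(ii)] If $f$ is convex, then $f$ is inverse-concave, $\dot f^1\le1/n$, and
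$\delta\ge1/n$.
\item[(iii)] Let $f$ be regular at the boundary and inverse-concave on the
boundary. Suppose that $0=a_1=\dots=a_\mu<a_{\mu+1}$, that $F(A)>0$, and that
$B_{kl}=0$ unless $k,l>\mu$. Then
\begin{equation}\label{eq:bic}
\ddot F(B,B)+2\sum_{k,l>\mu}\frac{\dot f^k}{a_l}B_{kl}^2\ge0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The inverse of $A^{-1}-sA^{-1}BA^{-1}$ is $A+sB+s^2BA^{-1}B+O(s^3)$.
Differentiating $1/F$ twice along this path shows that \eqref{eq:ic} is
equivalent to concavity of $F_*$. A concave function which is homogeneous of
degree one lies below its differential at any point, so
$1=f_*(1,\dots,1)\le\sum_k\dot f_*^k=F^{-2}\dot F(A^2)$. This proves (i).

If $f$ is convex, \eqref{eq:ic} follows from $\ddot F\ge0$ and the
Cauchy--Schwarz inequality. Also $f(x)\ge\sum_k\dot f^k(a)x_k$ for all $x$ and
$a$. Taking $x=(1,\dots,1)$ and using $\dot f^1\le\dot f^k$ gives
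$\dot f^1\le1/n$. Taking $a=(1,\dots,1)$ gives $\delta\ge1/n$.

For $\mu=1$, (iii) follows from \eqref{eq:ic} for $f(0,\cdot)$. The general case
follows by letting $a_2,\dots,a_\mu$ decrease to zero.
\end{proof}

Here is an example for case (1) which is outside the earlier results. For
$n\ge3$ let $f$ be the normalisation of
\[
\frac{\sigma_{n-1}}{\sigma_{n-2}}+\lambda H_{-2},\qquad\lambda>0 .
\]
This is concave. On $\partial\Gamma_+$ it is positive only where exactly one
argument vanishes, and it is regular there. Its restriction to the boundary is a
multiple of the harmonic mean. The dual of that restriction is linear, so the
boundary condition holds, but not strictly. At $A=I$ with $B$ trace-free, the
left side of \eqref{eq:ic} for $H_{-2}$ equals $-|B|^2/n$. Thus $f$ is not
inverse-concave when $\lambda$ is large. The dual of $f$ is then an example for
case (2) which is not concave.

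For case (3), note that $\delta>0$ for the power means $H_r$ with $r>0$, and for
any convex combination of an inverse-concave speed with $H/n$ which gives the
latter positive weight. All of these are inverse-concave \cite[Section 2]{A3}.

\begin{proof}[Proof of Corollary \ref{cor:examples}]
Part (a) follows from case (3), since $2\alpha+1\le3\alpha^2$. Part (b) follows
from case (4), since $\delta\ge1/n$ and $2\alpha-1\le\alpha^2$. For $H_2^2$ the
condition in case (4) reads $3\le8/\sqrt n$, and $(H/n)^2$ with $n=3$ is in case
(5). For (d), put $x=1/\alpha$. The condition is $(1-x)(1-x/2)\le n^{-x}$, which
holds because the left side is at most $e^{-3x/2}$ and $e^{3/2}>4$.
\end{proof}

\section{A maximum principle for the smallest curvature}

Besides \eqref{eq:h}, we use the equations
\begin{equation}\label{eq:Ss}
(\partial_t-\cL)S=\dot S(h^2)S,\qquad
(\partial_t-\cL)s=\dot S(h^2)s-(1+\alpha)S,
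\end{equation}
where $s=\langle x,\nu\rangle$; see \cite[Section 4]{AM}. In particular
$\min S$ is non-decreasing. Comparison with an enclosing sphere shows that
$T<\infty$.

The next lemma is a form of the tensor maximum principle
\cite[Theorem 3.2]{A3}; compare \cite[Lemma 5]{BCD}. We write $\dot S^k$ for the
diagonal entries of $\dot S$ in a principal frame.

\begin{lemma}\label{lem:contact}
Let $w$ be smooth with $\kappa_1\ge w$ on $M\times[0,t_0]$, $t_0>0$. Suppose
that at $(p,t_0)$ we have $w=\kappa_1=\dots=\kappa_\mu<\kappa_{\mu+1}$, with
$\mu<n$. In a principal frame at $p$, let $Y_{kl}=\nabla_1h_{kl}$ if
$k,l\le\mu$ or $k,l>\mu$, and $Y_{kl}=0$ otherwise. Then
$Y_{kl}=\nabla_1w\,\delta_{kl}$ for $k,l\le\mu$, and
\begin{align}\label{eq:contact}
(\partial_t-\cL)w&\ge\ddot S(Y,Y)
+2\sum_{k,l>\mu}\frac{\dot S^kY_{kl}^2}{\kappa_l-\kappa_1}
+2\sum_{l>\mu}\frac{\dot S^l(\nabla_lw)^2}{\kappa_l-\kappa_1}\\
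&\quad+\dot S(h^2)w-(\alpha-1)Sw^2 .\notag
\end{align}
If $\mu\ge2$, then $\nabla_kw=0$ for all $k\le\mu$.
\end{lemma}

\begin{proof}
The tensor $h-wg$ is non-negative, so its derivative vanishes on its kernel:
$\nabla_mh_{kl}=\nabla_mw\,\delta_{kl}$ for $k,l\le\mu$. By the Codazzi
identity, $\nabla_kw=\nabla_kh_{ll}=\nabla_lh_{kl}=0$ for distinct $k,l\le\mu$,
and $\nabla_1h_{kl}=\delta_{1k}\nabla_lw$ for $k\le\mu<l$.

Transport the frame in parallel along the geodesic with direction $e_k$ and
arclength $\tau$, and evaluate $h-wg$ on the vector
$e_1-\tau\sum_{l>\mu}(\kappa_l-\kappa_1)^{-1}\nabla_kh_{1l}(p)\,e_l$. The result
has a minimum at $\tau=0$, so
\[
\nabla_k\nabla_kh_{11}-\nabla_k\nabla_kw\ge
2\sum_{l>\mu}\frac{(\nabla_kh_{1l})^2}{\kappa_l-\kappa_1}.
\]
Also $\partial_th^1_1\le\partial_tw$. Now use \eqref{eq:h}, together with the
following consequence of \eqref{eq:hess}:
\[
\ddot S(\nabla_1h,\nabla_1h)=\ddot S(Y,Y)
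+2\sum_{l>\mu}\frac{\dot S^l-\dot S^1}{\kappa_l-\kappa_1}(\nabla_lw)^2.\qedhere
\]
\end{proof}

\section{The pinching estimates}\label{sec:estimates}

Theorem \ref{thm:main} rests on two estimates. In both, $M_t$, $0\le t<T$, is a
closed, smooth, strictly convex solution of \eqref{eq:flow}.

\begin{theorem}\label{thm:high}
Assume case (3), (4) or (5) of Theorem \ref{thm:main}, or else that $\alpha=1$
and $f$ is inverse-concave. For $0<\theta\le1$ put
\[
q(\theta)=\frac1\theta-\frac{n-1}{n-\theta}\quad\text{in case (5)},\qquad
q(\theta)=\frac1\theta-1\quad\text{otherwise}.
\]
Then the maximum of $F^{\alpha-1}q(\kappa_1/F)$ over $M_t$ is non-increasing. In
particular, there is a constant $C$ such that
\begin{equation}\label{eq:improve}
F/\kappa_1\le1+CF^{1-\alpha}\qquad\text{on }M\times[0,T).
\end{equation}
\end{theorem}

For $\alpha=1$ this is known \cite[Lemma 11]{AMZ}. It is included because it is
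needed below and requires no extra work.

\begin{theorem}\label{thm:one}
Assume case (1) or (2) of Theorem \ref{thm:main}.
\begin{enumerate}
\item[(i)] There is a constant $C_1$ such that $\kappa_n\le C_1\kappa_1$ on
$M\times[0,T)$.
\item[(ii)] For each $C_1$ there is a smooth scale-invariant function $u$ of the
second fundamental form with the following property. On any solution with
$\kappa_n\le C_1\kappa_1$, the function $u$ is a subsolution of a linear
parabolic equation without zero order term, and the inequality is strict
wherever $\nabla h\ne0$.
\end{enumerate}
\end{theorem}

\section{Differentiating functions of the principal radii}\label{sec:radii}

This section prepares for case (2), so $\alpha=1$. Parametrise $M_t$ by its
Gauss map, and let $\bar g$ and $\bn$ be the metric and connection of the unit
sphere. The eigenvalues of $\rr=\bn^2s+s\bar g$ are the principal radii. With
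$G=F_*$, the flow becomes $\partial_ts=-1/G(\rr)=-F$. Put
\[
N=F\rr,\qquad y=-\bn\log F,\qquad Z=F\,\bn\rr .
\]
Then $G(N)=1$, the tensor $Z$ is totally symmetric, $\bn_lN=Z_l-y_lN$, and
$\dot G(\bn_lN)=0$. Derivatives of $G$ are evaluated at $N$ unless otherwise
indicated, and $\dot G^m$, $G^{[lm]}$ have the meaning of $\dot f^m$, $f^{[lm]}$
in \eqref{eq:hess}.

The standard evolution equations \cite[Section 3]{AMZ} read
\begin{align*}
(F^{-2}\partial_t-\dot G^{kl}\bn_k\bn_l)F&=(\tr\dot G)F,\\
(F^{-2}\partial_t-\dot G^{kl}\bn_k\bn_l)\rr_{ij}
&=F^{-1}\big(\ddot G(Z_i,Z_j)-2y_iy_j\big)-(\tr\dot G)\rr_{ij}.
\end{align*}
Define $\cD=F^{-2}\partial_t-\dot G^{kl}\bn_k\bn_l+2\dot G^{kl}y_k\bn_l$. Since
$\ddot G(N,\cdot)=0$, the product rule gives
\begin{equation}\label{eq:N}
\cD N_{ij}=\ddot G(\bn_iN,\bn_jN)-2y_iy_j
+\dot G^{kl}\big(4y_k\bn_lN_{ij}+2y_ky_lN_{ij}\big).
\end{equation}

As in \cite[Section 6]{A3}, the gradient terms split into blocks. The important
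feature of the next formula is that $y_l$ occurs only with a factor $N_l$.

\begin{proposition}\label{prop:blocks}
Let $\varphi$ be a smooth symmetric function of the eigenvalues of $N$. At a
point where $N=\diag(N_1,\dots,N_n)$ has distinct eigenvalues, put
\[
b_{lm}=\bn_lN_{mm},\qquad b_l=\diag(b_{l1},\dots,b_{ln}),\qquad
D_{lm}=\dot\varphi^l\dot G^m-\dot\varphi^m\dot G^l .
\]
Then $\cD\varphi=\sum_lQ_l+\sum_{j<l<m}Q_{jlm}$, where
\begin{align*}
Q_l&=\dot\varphi^l\ddot G(b_l,b_l)-\dot G^l\ddot\varphi(b_l,b_l)
+2\sum_{m\ne l}D_{lm}\Big(\frac{(b_{lm}+N_ly_l)^2}{N_m-N_l}+N_ly_l^2\Big),\\
Q_{jlm}&=2Z_{jlm}^2\sum_{\mathrm{cyclic}}
\big(\dot\varphi^jG^{[lm]}-\dot G^j\varphi^{[lm]}\big).
\end{align*}
\end{proposition}

\begin{proof}
We have $\cD\varphi=\sum_l\dot\varphi^l\cD N_{ll}
-\sum_l\dot G^l\ddot\varphi(\bn_lN,\bn_lN)$. Expand this using \eqref{eq:N} and
\eqref{eq:hess}. The entries of $\bn N$ with three distinct indices give
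$Q_{jlm}$, and the diagonal entries give the first two terms of $Q_l$. By the
symmetry of $Z$, the remaining entries are $\bn_mN_{ml}=b_{lm}+N_my_l$ with
$m\ne l$. The square of such an entry has coefficient
\[
2\big(\dot\varphi^mG^{[lm]}-\dot G^m\varphi^{[lm]}\big)=\frac{2D_{lm}}{N_m-N_l}.
\]
Since $\sum_m\dot G^mb_{lm}=0$ and $\sum_m\dot G^mN_m=1$,
\begin{equation}\label{eq:Dsum}
\sum_mD_{lm}b_{lm}=-\dot G^l\bn_l\varphi,\qquad
\sum_mD_{lm}N_m=\dot\varphi^l-\dot G^l\sum_m\dot\varphi^mN_m .
\end{equation}
Hence the terms of \eqref{eq:N} which contain $y_l$ explicitly contribute
$-2\sum_mD_{lm}(2y_lb_{lm}+N_my_l^2)$. It remains to use the identity
\[
\frac{(b+N_my)^2}{N_m-N_l}-2yb-N_my^2=\frac{(b+N_ly)^2}{N_m-N_l}+N_ly^2.\qedhere
\]
\end{proof}

In a frame diagonalising $N$ we write
\[
\|Z\|^2=\sum_l\big(|b_l|^2+N_ly_l^2\big)+\sum_{j<l<m}Z_{jlm}^2 .
\]
For $N>0$ this vanishes only if $Z=0$. Because $y_l=\dot G(Z_l)$, the quantities
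$\cD\varphi$, $\bn\varphi$ and $\|Z\|$ are continuous functions of the diagonal
matrix $N$ and the symmetric tensor $Z$. It therefore suffices to prove
inequalities between them when the eigenvalues of $N$ are distinct.

\section{Proof of the estimates}

\subsection{Proof of Theorem \ref{thm:high}}

Let $\beta=1-1/\alpha$. The function $q$ decreases strictly from $\infty$ to $0$
and satisfies $q\ge1/\theta-1$, so \eqref{eq:improve} follows from the
monotonicity. It is enough to compare with the initial time.

Let $C_0$ be the initial maximum and let $\varepsilon>0$. Define
$\theta(S,t)\in(0,1)$ and $W(S,t)$ by
\[
S^\beta q(\theta)=C_0+\varepsilon(1+t),\qquad W=\theta S^{1/\alpha}=\theta F.
\]
Then $W_t<0$, and $\kappa_1>W$ initially. We show that $\kappa_1>W$ persists,
and then let $\varepsilon\to0$. Put $\rho(\theta)=1+q/(\theta q')$, which lies
in $(0,1)$ for both choices of $q$. Then $S\theta_S=\beta\theta(1-\rho)$, and
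\begin{equation}\label{eq:aE}
a:=\frac{SW_S}{W}=1-\beta\rho>0,\qquad
E:=-\frac{S^2W_{SS}}W=\beta\rho(1-\beta\rho)+\beta^2\theta\rho'(1-\rho).
\end{equation}

Consider a first point of contact. It is not umbilic, since $\theta<1$. Apply
Lemma \ref{lem:contact} to $w=W(S,t)$, and write $v=\nabla\log S$. With
\eqref{eq:Ss} this gives
\begin{align}\label{eq:three}
0>W_t&\ge I+W\sum_{l>\mu}\dot S^lv_l^2\Big(\frac{2a^2W}{\kappa_l-\kappa_1}-E\Big)\\
&\quad+(\alpha-1)F^{\alpha-1}W\big(\rho\,\dot F(h^2)-\theta F^2\big),\notag
\end{align}
where
\[
I=\ddot S(Y,Y)+2\sum_{k,l>\mu}\frac{\dot S^kY_{kl}^2}{\kappa_l-\kappa_1}
-EW\sum_{k\le\mu}\dot S^kv_k^2 .
\]

In all the cases $f$ is inverse-concave. Since $\dot S(Y)=Sv_1$, inequality
\eqref{eq:ic} gives
\[
\ddot S(Y,Y)+2\sum_{k,l}\frac{\dot S^kY_{kl}^2}{\kappa_l}
\ge\Big(1+\frac1\alpha\Big)Sv_1^2 .
\]
If $\mu\ge2$, then $v_k=0$ and $Y_{kk}=0$ for $k\le\mu$, so $I\ge0$. If $\mu=1$,
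put $m=\dot f^1\kappa_1/F\in(0,1)$. Then $Y_{11}=aWv_1$ and
$\dot S^1W=\alpha mS$, so
\[
I\ge\Big(1+\frac1\alpha-\alpha m(2a^2+E)\Big)Sv_1^2 .
\]
For convex $f$ we also have $\ddot S(Y,Y)\ge\beta Sv_1^2$, and hence
$I\ge(\beta-\alpha mE)Sv_1^2$. Thus \eqref{eq:three} is contradicted once we
verify the three conditions
\begin{align}
&\alpha^2m(2a^2+E)\le\alpha+1,\quad\text{or $f$ is convex and }\alpha mE\le\beta;
\label{eq:c1}\\
&E\,(\kappa_n-\kappa_1)\le2a^2\theta F;\label{eq:c2}\\
&\rho\,\dot F(h^2)\ge\theta F^2.\label{eq:c3}
\end{align}

Suppose first that $q=1/\theta-1$. Then
\[
\rho=\theta,\qquad a=1-\beta\theta,\qquad E=\beta\theta(1+\beta-2\beta\theta)\ge0,
\]
and \eqref{eq:c3} is part of Lemma \ref{lem:algebra}(i). If $\alpha=1$, then
$a=1$ and $E=0$, so the other two conditions are immediate.

In cases (3) and (4) let $K=1/\delta$. Monotonicity of $f$ gives
$\kappa_n\le KF$, and the hypotheses give $K\beta(1+\beta)\le2$. For
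\eqref{eq:c2} it suffices to show that
\[
2(1-\beta\theta)^2-\beta(1+\beta-2\beta\theta)(K-\theta)\ge0
\qquad(0\le\theta\le1).
\]
The left side is affine in $\theta$. At $\theta=0$ it equals
$2-K\beta(1+\beta)\ge0$. At $\theta=1$ it equals $(1-\beta)(2-\beta-K\beta)$,
which is non-negative because $K\beta\le2/(1+\beta)\le2-\beta$. Only
\eqref{eq:c1} remains in these two cases.

\emph{Case (3).} Direct calculation gives
\[
\alpha^2(2a^2+E)=\alpha+1+(1-\theta)(\alpha-1)(2\alpha+1).
\]
By Lemma \ref{lem:algebra}(i) and Euler's identity,
$1\le F^{-2}\dot F(h^2)\le m\theta+(1-m)K$. Equivalently,
$m(1-\theta)\le(1-m)(K-1)$. The hypothesis of case (3) can be written as
$(K-1)(\alpha-1)(2\alpha+1)\le\alpha+1$. Therefore
\[
\alpha^2m(2a^2+E)\le m(\alpha+1)+(1-m)(\alpha+1)=\alpha+1 .
\]

\emph{Case (4).} With $\xi=(\alpha-1)(1-\theta)$ we have
$\alpha mE/\beta=\dot f^1\theta^2(1+2\xi)$. Since $\dot f^1\le1/n$ and
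$\theta^2(1-\theta)\le4/27$, this is at most
$\frac1n(1+\frac8{27}(\alpha-1))$, which is at most $1$ when $\alpha\le2n$. If
$f=H_\alpha$, then $\dot f^1=\theta^{\alpha-1}/n\le e^{-\xi}/n$, and the
expression is at most $2/n\le1$.

\emph{Case (5).} Here $\beta\le\frac2{n+1}\le\frac12$. With
$\Delta=n-2\theta+\theta^2\ge n-1$, we compute
\[
\rho=\frac{(n-1)\theta}\Delta,\qquad
1-\rho=\frac{(1-\theta)(n-\theta)}\Delta,\qquad
\rho'=\frac{(n-1)(n-\theta^2)}{\Delta^2}\le\frac32 .
\]
Condition \eqref{eq:c3} holds because
\[
\dot F(h^2)=\frac{|h|^2}n\ge\frac{F^2}n\Big(\theta^2+\frac{(n-\theta)^2}{n-1}\Big)
=\frac{\Delta F^2}{n-1}.
\]
Since $\rho(1-\beta\rho)\le1-\beta$ and $\alpha\le2$, equation \eqref{eq:aE}
gives $\alpha E/\beta\le\frac52$. Together with $m\le1/n\le\frac13$ this proves
\eqref{eq:c1}.

For \eqref{eq:c2}, note that $\kappa_n-\kappa_1\le n(1-\theta)F$. Also
$\beta(n-1)\le n-2$, so $a\Delta=\Delta-\beta(n-1)\theta\ge n(1-\theta)$. Hence
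\begin{align*}
\frac{n(1-\theta)E}\theta
&=\frac{\beta n(n-1)(1-\theta)}{\Delta^2}
\Big(a\Delta+\beta(1-\theta)\frac{(n-\theta^2)(n-\theta)}\Delta\Big)\\
&\le a^2\beta(n-1+\beta n)\le2a^2 .
\end{align*}
This completes the proof of Theorem \ref{thm:high}.\qed

\subsection{Proof of Theorem \ref{thm:one} in case (1)}\label{sec:concave}

Put $A=h/F$, $B=\nabla A$, $v=\nabla\log F$ and
$\cP=\partial_t-\cL-2\dot F^{kl}v_k\nabla_l$. The eigenvalues of $A$ are
$a_1\le\dots\le a_n$, and $a_n\ge1$. With derivatives of $F$ evaluated at $A$,
equations \eqref{eq:h} and \eqref{eq:Ss} give $\cP A^i_j=\ddot F(B^i,B_j)$.

Let $u=|A|$, and let $B_k^\perp$ be the component of $B_k$ orthogonal to $A$.
Since $A\ge0$ and $F$ is concave,
\[
\cP u\le-u^{-1}\dot F^{kl}\langle B_k^\perp,B_l^\perp\rangle\le0 .
\]
Thus $A$ remains in a compact set $\cK=\{A\ge0:\ F(A)=1,\ |A|\le C_0\}$. By
regularity at the boundary, $F$ is smooth with $\dot F>0$ near $\cK$. Below,
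$c$ and $C$ denote positive constants depending only on $f$ and $\cK$. Since
$\dot F(B_k)=0$ and $\dot F(A)=1$, we have
$B_k=B_k^\perp-\dot F(B_k^\perp)A$. Therefore
\begin{equation}\label{eq:strictA}
\cP u\le-c|B|^2 .
\end{equation}
In a principal frame the Codazzi identity gives
\begin{equation}\label{eq:codazzi}
a_mv_l=B_{mlm}-B_{lmm}\qquad(m\ne l).
\end{equation}
So $B=0$ implies $\nabla h=0$, and (ii) is proved.

Now suppose that a smooth function $\omega$ touches $a_1$ from below for the
first time, at a point where $\omega\le\omega_0$. Here $\omega_0$ is a small
constant depending on $f$ and $\cK$. We claim that at this point
\begin{equation}\label{eq:almost}
\cP\omega\ge-C\big(\omega|B|^2+|\nabla\omega||B|\big).
\end{equation}
Apply Lemma \ref{lem:contact} to $w=F\omega$. Write $Y/F=X+\tau\Pi$, where $X$
is the block with indices greater than $\mu$, $\Pi$ is the projection onto the
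first $\mu$ coordinates, and $\tau=\nabla_1\omega+\omega v_1$. Then
\[
\cP\omega\ge\ddot F(X+\tau\Pi,X+\tau\Pi)
+2\sum_{k,l>\mu}\frac{\dot f^kX_{kl}^2}{a_l-\omega}.
\]
Equation \eqref{eq:codazzi} with $l=1$ and $m=n$ gives $|v_1|\le2|B|$. Hence
$|X|+|\tau|\le C|B|$ and $|\tau|\le|\nabla\omega|+2\omega|B|$.

The matrix $A^\circ=A-\omega I$ lies on the boundary of the positive cone, close
to $\cK$. We have $|\ddot F(A)-\ddot F(A^\circ)|\le C\omega$ and
$\dot f^k(A)\ge(1-C\omega)\dot f^k(A^\circ)$. It follows that
\begin{align*}
\cP\omega&\ge(1-C\omega)\Big(\ddot F(A^\circ)(X,X)
+2\sum_{k,l>\mu}\frac{\dot f^k(A^\circ)X_{kl}^2}{a_l-\omega}\Big)\\
&\quad-C'\big(\omega|B|^2+|\nabla\omega||B|\big).
\end{align*}
The large bracket is non-negative by \eqref{eq:bic}, which proves
\eqref{eq:almost}.

Take $\omega=\eta e^{\Lambda u-t}$. By \eqref{eq:strictA},
\[
\cP\omega\le-\omega\big(c\Lambda|B|^2+c\Lambda^2|\nabla u|^2+1\big),
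\]
whereas \eqref{eq:almost} and Young's inequality give
\[
\cP\omega\ge-\omega\big(C|B|^2+c\Lambda^2|\nabla u|^2\big).
\]
The constants do not depend on $\Lambda$ or $\eta$, so these inequalities are
incompatible for $\Lambda=C/c$. Fix this $\Lambda$, and choose $\eta$ so small
that $\eta e^{\Lambda C_0}\le\omega_0$ and $\omega<a_1$ initially. Then contact
never occurs. Thus $\kappa_1\ge\eta e^{-T}F\ge\eta e^{-T}\kappa_n/C_0$, which
proves (i).\qed

\subsection{Proof of Theorem \ref{thm:one} in case (2)}

We use the notation of Section \ref{sec:radii}, with $N_1\le\dots\le N_n$. Then
$N_n=F/\kappa_1\ge1$. By Theorem \ref{thm:high} with $\alpha=1$, the matrix $N$
remains in a compact set $\cK=\{0\le N\le C_0I:\ G(N)=1\}$, near which $G$ is
smooth with $\dot G>0$. In this subsection $c$ and $C$ depend on $f$, on $\cK$,
and on the lower bounds for eigenvalues which are in force.

The first step is to find a strict subsolution.

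\begin{lemma}\label{lem:strict}
For each $\varepsilon>0$ there is a smooth positive function $u$ of $N$ such
that $\cD u\le-c\|Z\|^2$ wherever $N\in\cK$ and $N_{n-1}\ge\varepsilon$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:blocks} to $\psi=\lambda^{-1}\sum_m\gamma_m$, where
$\gamma_m=e^{\lambda N_m}$ and $\lambda\ge5$. We have $\dot\psi^m=\gamma_m$,
$\ddot\psi(b_l,b_l)=\lambda\sum_m\gamma_mb_{lm}^2$ and $\psi^{[lm]}\ge\lambda$.
Concavity of $G$ gives $\ddot G(b_l,b_l)\le0$, $Q_{jlm}\le-cZ_{jlm}^2$, and
\[
\frac{D_{lm}}{N_m-N_l}=\gamma_lG^{[lm]}-\dot G^l\psi^{[lm]}\le-c .
\]

If $N_l\le\frac12$, then $\sum_mD_{lm}\le Ce^{\lambda/2}-ce^\lambda$ with
constants independent of $\lambda$. Fix $\lambda$ so that this is at most $-1$.
Then $Q_l\le-c(|b_l|^2+N_ly_l^2)$.

If $N_l>\frac12$, write
$N_ly_l^2=N_l^{-1}\big((b_{lm}+N_ly_l)^2-b_{lm}^2\big)-2y_lb_{lm}$. Using
\eqref{eq:Dsum} and $-2D_{lm}/N_l\le4\gamma_m\dot G^l$, we obtain
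\begin{align*}
Q_l&\le-(\lambda-4)\dot G^l\sum_m\gamma_mb_{lm}^2
+2\sum_{m\ne l}\frac{D_{lm}}{N_m-N_l}\,\frac{N_m}{N_l}\,(b_{lm}+N_ly_l)^2\\
&\quad+4\dot G^ly_l\bn_l\psi .
\end{align*}
Some $m\ne l$ has $N_m\ge\varepsilon$, so the first line is at most
$-c(|b_l|^2+y_l^2)$.

Altogether $\cD\psi\le-c\|Z\|^2+C|\bn\psi|^2$. The function
$u=e^{\Lambda_0\psi}$ has the required property when $\Lambda_0$ is large.
\end{proof}

On a solution with $\kappa_n\le C_1\kappa_1$ we have
$C_1^{-1}I\le N\le C_1I$, so the lemma proves (ii).

The second step concerns the small eigenvalues. Fix $1\le k<n$ and suppose that
$N_{k+1}\ge\varepsilon$. Put
\[
\sigma=\sum_{a\le k}N_a,\qquad
\varphi=\sum_{a\le k}\Big(N_a-\frac L2N_a^2\Big).
\]
If $\sigma_0\le\min\{\varepsilon/2,1/(2L)\}$, then on $\{\sigma<\sigma_0\}$ the
function $\varphi$ is smooth in $N$ and satisfies
$\frac34\sigma\le\varphi\le\sigma$.

\begin{lemma}\label{lem:small}
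There are $L$, $\sigma_0$ and $C$ such that, wherever $N\in\cK$,
$N_{k+1}\ge\varepsilon$ and $\sigma<\sigma_0$,
\[
\cD\varphi\ge-C\big(\varphi\|Z\|^2+|\bn\varphi|\,\|Z\|\big).
\]
If $k=n-1$, the term $\varphi\|Z\|^2$ can be omitted.
\end{lemma}

\begin{proof}
Indices $a,d\le k$ are called small, and indices $i,j>k$ large. During the proof
$c$ and $C$ are independent of $L$, while $C_L$ may depend on it. We choose $L$
large and then $\sigma_0$ small. We have
\[
\dot\varphi^a=1-LN_a\in[\tfrac12,1],\quad \dot\varphi^i=0,\quad
\varphi^{[ad]}=-L,\quad \varphi^{[ai]}=-\frac{\dot\varphi^a}{N_i-N_a},\quad
\varphi^{[ij]}=0 .
\]
Let $N^\circ$ be obtained from $N$ by replacing the small eigenvalues by zero.
Inequality \eqref{eq:bic} holds for $G$ at $N^\circ$, and the first two
derivatives of $G$ at $N$ and at $N^\circ$ differ by at most $C\sigma$.

\emph{The terms $Q_{jlm}$.} If at least two indices are small, the cyclic sum is
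at least $cL-C\ge0$. If none is small, it vanishes. For indices $a,i,j$ it equals
\[
\dot\varphi^a\Big(G^{[ij]}+\frac{\dot G^i}{N_j-N_a}+\frac{\dot G^j}{N_i-N_a}\Big),
\]
which is at least $-C\sigma$ by \eqref{eq:bic}.

\emph{The terms $Q_i$.} Here $D_{ia}=-\dot\varphi^a\dot G^i$ and $D_{ij}=0$.
Since $N_i\ge\varepsilon$,
\[
Q_i\ge2\dot G^i\sum_a\dot\varphi^a
\Big(\frac{(b_{ia}+N_iy_i)^2}{N_i}-N_iy_i^2\Big)
\ge4\dot G^iy_i\bn_i\varphi\ge-C|\bn\varphi|\,\|Z\| .
\]

\emph{The terms $Q_a$.} Write $b_a=b'+b''$, where $b'$ contains the entries with
small indices and $b''$ the others. For $L$ large,
\[
\frac{D_{ad}}{N_d-N_a}=\dot\varphi^aG^{[ad]}+L\dot G^a\in[0,C_L].
\]
Since $D_{ai}=\dot\varphi^a\dot G^i$, it follows that $\sum_mD_{am}\ge c$ when
$\sigma_0$ is small. Thus
\begin{equation}\label{eq:Qa}
Q_a\ge\dot\varphi^a\Big(\ddot G(b_a,b_a)
+2\sum_i\frac{\dot G^i}{N_i}(b_{ai}+N_ay_a)^2\Big)+cL|b'|^2+cN_ay_a^2 .
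\end{equation}
The matrix $N^\circ$ is invariant under permutations of the small indices. Hence
$\ddot G(N^\circ)(b',b'')$ depends on $b'$ only through
$\tr b'=\bn_a\varphi+L\sum_dN_db_{ad}$, and so
\[
\ddot G(b_a,b_a)\ge\ddot G(N^\circ)(b'',b'')
-C|b'|^2-C|\bn\varphi||b_a|-C_L\sigma|b_a|^2 .
\]
Moreover,
\[
2\sum_i\frac{\dot G^i}{N_i}(b_{ai}+N_ay_a)^2
\ge2\sum_i\frac{\dot G^i(N^\circ)}{N_i}b_{ai}^2
-C\sigma|b_a|^2-CN_a|y_a||b_a| .
\]
The two terms evaluated at $N^\circ$ have non-negative sum by \eqref{eq:bic}.
The term $CN_a|y_a||b_a|$ is absorbed by the last term of \eqref{eq:Qa}, at the
cost of $C\sigma|b_a|^2$. For $L$ large we conclude that
\[
Q_a\ge|b'|^2-C_L\sigma|b_a|^2-C|\bn\varphi||b_a| .
\]
Summing the estimates proves the first assertion.

If $k=n-1$, there are no triples $a,i,j$, and $\sum_m\dot G^mb_{am}=0$ gives
$|b_a|\le C|b'|$. For small $\sigma_0$ the term $|b'|^2$ then absorbs
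$C_L\sigma|b_a|^2$.
\end{proof}

We now prove by downward induction on $k$ that $N_k$ has a positive lower bound
$\varepsilon_k$ on $[0,T)$. We may take $\varepsilon_n=1$. Given
$\varepsilon_{k+1}$, let $\varphi$ and $\sigma_0$ be as in Lemma
\ref{lem:small}. If $k=n-1$, put $\omega=\eta e^{-t}$. If $k<n-1$, put
$\omega=\eta e^{\Lambda u-t}$, where $u$ is given by Lemma \ref{lem:strict} with
$\varepsilon=\varepsilon_{n-1}$. Once $\Lambda$ is fixed, choose $\eta$ so small
that $\omega<\sigma_0/4$ always, and $\varphi>\omega$ initially wherever
$\sigma<\sigma_0$.

Since $\varphi>\omega$ wherever $\sigma_0/2\le\sigma<\sigma_0$, a first failure
of this inequality must occur at a point with $\sigma<\sigma_0/2$. There
$\varphi=\omega$, $\bn\varphi=\bn\omega$ and $\cD\varphi\le\cD\omega$. If
$k=n-1$, Lemma \ref{lem:small} gives $0\le\cD\omega=-F^{-2}\omega$, which is
absurd. If $k<n-1$, the two lemmas give
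\[
-C\big(\|Z\|^2+\Lambda|\bn u|\,\|Z\|\big)\le\frac{\cD\omega}\omega
\le-c\Lambda\|Z\|^2-c\Lambda^2|\bn u|^2-F^{-2}.
\]
As in Section \ref{sec:concave}, this is impossible for large $\Lambda$.

Hence $kN_k\ge\sigma\ge\min\{\sigma_0,\eta e^{-T}\}$, which completes the
induction. Finally $\kappa_n/\kappa_1=N_n/N_1\le C_0/\varepsilon_1$, proving
(i).\qed

\section{Application to evolving hypersurfaces}

We now deduce Theorem \ref{thm:main}, following the scheme of \cite{A1} and
\cite{AM}. Short time existence and uniqueness are standard, since the support
function satisfies a scalar parabolic equation. Let $[0,T)$ be the maximal
interval on which the solution is smooth and strictly convex. Let $r_-(t)$ and
$r_+(t)$ be the inradius and circumradius of $M_t$.

In all five cases
\begin{equation}\label{eq:pinch}
\kappa_n\le C_1\kappa_1\qquad\text{on }M\times[0,T).
\end{equation}
For $\alpha=1$ this is Theorem \ref{thm:one}. For $\alpha>1$ it follows from
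\eqref{eq:improve}, the lower bound on $F$, and $\delta\kappa_n\le F$.

We use three known facts.
\begin{enumerate}
\item[(F1)] A closed convex hypersurface satisfying \eqref{eq:pinch} has
$r_+\le C(n,C_1)r_-$ \cite[Section 5]{A1}.
\item[(F2)] Suppose that a family of closed convex hypersurfaces satisfies
$\kappa_n\le(1+\varepsilon)\kappa_1+C(\varepsilon)$ for every $\varepsilon>0$,
and that $r_+\to0$. Then $r_+/r_-\to1$ \cite[Theorem 3.1]{AM}.
\item[(F3)] While the principal curvatures stay in a compact subset of
$\Gamma_+$, all derivatives of $h$ satisfy bounds which are interior in time.
This follows from the Evans--Krylov and Schauder estimates \cite{Lb}. The
equation is concave for local graphs in case (1), and for the support function
in the other cases; see \cite[Section 2]{AMZ}.
\end{enumerate}

\subsection*{Contraction to a point}
We use Tso's argument \cite{Ts}. Fix $t_1<T$, let $r=r_-(t_1)$, and place the
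origin at the centre of an inscribed ball of $M_{t_1}$. By \eqref{eq:pinch},
$\dot S(h^2)\ge cS^{1+1/\alpha}$. At a spatial maximum of $V=S/(2s-r)$ with
$t\le t_1$, equations \eqref{eq:Ss} give
\[
\partial_tV\le V^2\big(2(1+\alpha)-cr^{1+1/\alpha}V^{1/\alpha}\big).
\]
Hence $V\le Cr^{-1-\alpha}$, and (F1) yields $F\le C/r_-$ at time $t_1$.

If $r_-$ had a positive lower bound, the curvatures would stay in a compact
subset of $\Gamma_+$, and by (F3) the solution would extend beyond $T$. So
$r_\pm\to0$, and $M_t$ contracts to a point $z$. Comparison with spheres gives
$r_-\le\ell\le r_+$.

We also record a consequence of sphere comparison. If $r_+/r_-\to1$, then $M_t$
lies between concentric spheres of radii $(1\pm o(1))\ell(t)$. By time $T$ the
outer sphere has shrunk to radius $o(\ell(t))$, and it still encloses $z$. With
the origin at $z$ from now on, we have shown that
\begin{equation}\label{eq:centre}
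r_+/r_-\to1\quad\text{implies}\quad s/\ell\to1\ \text{uniformly}.
\end{equation}

\subsection*{Roundness for $\alpha>1$}
On the cone \eqref{eq:pinch} we have $F-\kappa_1\ge c(\kappa_n-\kappa_1)$. So
\eqref{eq:improve} gives $\kappa_n/\kappa_1\le1+CF^{1-\alpha}$. Thus (F2)
applies, and $s/\ell\to1$ by \eqref{eq:centre}.

For a lower bound on the speed we use a device of Smoczyk \cite{Sm}. If the
point $p$ is enclosed by $M_{t_0}$, then
$\langle x-p,\nu\rangle+(1+\alpha)(t-t_0)S$ remains non-negative for $t\ge t_0$,
by \eqref{eq:Ss} and the maximum principle. Given $t$ near $T$ and a point of
$M_t$ with normal $\nu_0$, choose $t_0$ with $\ell(t_0)=3\ell(t)$, and take
$p=2\ell(t)\nu_0$. This gives $S\ge c\ell^{-\alpha}$.

The curvatures of $M_t/\ell$ therefore stay in a compact subset of $\Gamma_+$.
By (F3) and interpolation, $s/\ell\to1$ in $C^\infty(\mathbb S^n)$.

\subsection*{Roundness for $\alpha=1$}
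After parabolic rescaling by $\ell(t)$, the hypersurfaces have bounded
curvature, and their inradius and diameter are comparable to $1$. They are
therefore covered by a bounded number of graphs with bounded $C^2$ norm. In
these graphs, by \eqref{eq:pinch}, the equation \eqref{eq:Ss} for $F$ is
uniformly parabolic with bounded coefficients. Since $\max F\ge1/r_+$, the
Krylov--Safonov Harnack inequality \cite{Lb} gives $F\ge c/\ell$, as in
\cite{A1}. By (F3), the rescaled solutions have uniform bounds on all
derivatives.

Let $t_j\to T$. The solutions rescaled by $\ell(t_j)$ about the times $t_j$
subconverge smoothly, on a fixed time interval about zero, to a closed strictly
convex solution satisfying \eqref{eq:pinch}. Let $u$ be the function in Theorem
\ref{thm:one}(ii). Its maximum over $M_t$ is monotone and bounded, so on the
limit its maximum is constant in time. By the strong maximum principle $u$ is
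constant on the limit, and so $\nabla h=0$ there. The limit is thus a shrinking
sphere. Hence $r_+/r_-\to1$, and again $s/\ell\to1$ in $C^\infty(\mathbb S^n)$.

\subsection*{Convergence of the embeddings}
Let $\tau=-\log\ell$ and $\zeta=s/\ell-1$. On $\mathbb S^n$,
\[
\partial_\tau\zeta=\frac\alpha n\bar\Delta\zeta+(1+\alpha)\zeta+R,
\qquad |R|\le C\|\zeta\|_{C^2}^2 .
\]
Interpolation with the bounds on higher derivatives gives
$\|R\|_{L^2}=o(\|\zeta\|_{L^2})$. The linear part has eigenvalues at least $1$
on spherical harmonics of degree at most one, and at most $-2/n$ on the others.

Let $E_+$ and $E_-$ be the squared $L^2$ norms of the corresponding two
components of $\zeta$. For large $\tau$ the difference $E_+-E_-$ is
non-decreasing, and it tends to zero, so $E_+\le E_-$. It follows that
$E_-'\le-\frac2nE_-$ for large $\tau$. Thus $\zeta$ decays exponentially in
$L^2$, and by interpolation in every $C^k$.

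Finally, $\partial_t\nu=\nabla S$. In the time $\tau$, the Gauss maps
$\nu_t:M\to\mathbb S^n$ therefore move by a vector field on $\mathbb S^n$ which
decays exponentially in every $C^k$. They converge smoothly to a
diffeomorphism. The embeddings
$x_t/\ell=(1+\zeta\circ\nu_t)\nu_t+(\bn\zeta)\circ\nu_t$ converge smoothly to
the same limit. This proves Theorem \ref{thm:main}.\qed

\begin{thebibliography}{99}
\small

\bibitem{A1} B.~Andrews, {\it Contraction of convex hypersurfaces in Euclidean
space}, Calc. Var. Partial Differential Equations {\bf 2} (1994), 151--171.

\bibitem{A2} \bysame, {\it Gauss curvature flow: the fate of the rolling
stones}, Invent. Math. {\bf 138} (1999), 151--161.

\bibitem{A3} \bysame, {\it Pinching estimates and motion of hypersurfaces by
curvature functions}, J. Reine Angew. Math. {\bf 608} (2007), 17--33.

\bibitem{A4} \bysame, {\it Moving surfaces by non-concave curvature functions},
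Calc. Var. Partial Differential Equations {\bf 39} (2010), 649--657.

\bibitem{AC} B.~Andrews and X.~Chen, {\it Surfaces moving by powers of Gauss
curvature}, Pure Appl. Math. Q. {\bf 8} (2012), 825--834.

\bibitem{AGN} B.~Andrews, P.~Guan and L.~Ni, {\it Flow by powers of the Gauss
curvature}, Adv. Math. {\bf 299} (2016), 174--201.

\bibitem{AM} B.~Andrews and J.~McCoy, {\it Convex hypersurfaces with pinched
principal curvatures and flow of convex hypersurfaces by high powers of
curvature}, Trans. Amer. Math. Soc. {\bf 364} (2012), 3427--3447.

\bibitem{AMZ} B.~Andrews, J.~McCoy and Y.~Zheng, {\it Contracting convex
hypersurfaces by curvature}, Calc. Var. Partial Differential Equations {\bf 47}
(2013), 611--665.

\bibitem{BG} B.~Bian and P.~Guan, {\it A microscopic convexity principle for
nonlinear partial differential equations}, Invent. Math. {\bf 177} (2009),
307--335.

\bibitem{BCD} S.~Brendle, K.~Choi and P.~Daskalopoulos, {\it Asymptotic behavior
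of flows by powers of the Gaussian curvature}, Acta Math. {\bf 219} (2017),
1--16.

\bibitem{Ch} B.~Chow, {\it Deforming convex hypersurfaces by the $n$th root of
the Gaussian curvature}, J. Differential Geom. {\bf 22} (1985), 117--138.

\bibitem{GLW} S.~Gao, H.~Li and X.~Wang, {\it Self-similar solutions to fully
nonlinear curvature flows by high powers of curvature}, arXiv:2011.04200.

\bibitem{Hu} G.~Huisken, {\it Flow by mean curvature of convex surfaces into
spheres}, J. Differential Geom. {\bf 20} (1984), 237--266.

\bibitem{LWW} H.~Li, X.~Wang and J.~Wu, {\it Contracting axially symmetric
hypersurfaces by powers of the $\sigma_k$-curvature}, arXiv:1905.05571.

\bibitem{Lb} G.~Lieberman, ``Second order parabolic differential equations'',
World Scientific, 1996.

\bibitem{LWZZ} T.~Luo, Y.~Wei, R.~Zhang and R.~Zhou, {\it Entropy and
round-point convergence for the $\sigma_k$-curvature flow}, arXiv:2611.03249.

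\bibitem{Ly} S.~Lynch, {\it Convexity estimates for hypersurfaces moving by
concave curvature functions}, arXiv:2007.07791.

\bibitem{Sn} O.~Schn\"urer, {\it Surfaces contracting with speed $|A|^2$},
J. Differential Geom. {\bf 71} (2005), 347--363.

\bibitem{Sz} F.~Schulze, {\it Convexity estimates for flows by powers of the
mean curvature}, with an appendix by F.~Schulze and O.~Schn\"urer, Ann. Sc.
Norm. Super. Pisa Cl. Sci. (5) {\bf 5} (2006), 261--277.

\bibitem{Sm} K.~Smoczyk, {\it Starshaped hypersurfaces and the mean curvature
flow}, Manuscripta Math. {\bf 95} (1998), 225--236.

\bibitem{Ts} K.~Tso, {\it Deforming a hypersurface by its Gauss--Kronecker
curvature}, Comm. Pure Appl. Math. {\bf 38} (1985), 867--882.

\end{thebibliography}
\end{document}
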